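\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\numberwithin{equation}{section}
\newtheorem{example}{Example}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\title[Generation of Hecke fields]{Generation of Hecke fields by twisted $L$-values of prime conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a newform of even weight and trivial character, with Hecke field $K_f$. The algebraic part of the central $L$-value of $f$ twisted by a Dirichlet character $\chi$ lies in $K_f(\chi)$. For every large prime $p$, and all but $O(p/(\log p)^{1/55})$ of the characters mod $p$, we show that this single number generates $K_f(\chi)$ over $\Q$, unless the functional equation forces it to be real, in which case it generates the maximal real subfield. In particular this holds for every character of order $p-1$.
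\end{abstract}

\maketitle

\section{Introduction}

For a holomorphic newform $f$ of even weight $\kappa_f$, level $N_f$ and trivial character, let $\lambda_f(n)n^{(\kappa_f-1)/2}$ be the Fourier coefficients, $K_f$ the totally real field they generate, and $\omega_f=\pm1$ the root number. For a non-principal character $\chi$ modulo a prime $p\nmid N_f$, write $G(\chi)$ for the Gauss sum and $L(f,\chi)$ for the value of $\sum\lambda_f(n)\chi(n)n^{-s}$ at $s=1/2$. Shimura \cite[Theorem 1]{Shimura} showed that $f$ and its conjugates have nonzero periods $\Omega^{\pm}$, which we fix, such that the numbers
$$ \LL(f,\chi):=G(\overline\chi)L(f,\chi)/\Omega_f^{\chi(-1)} $$
lie in $K_f(\chi)$ and satisfy
\begin{equation}\label{recip}
\LL(f,\chi)^\sigma=\LL(f^\sigma,\chi^\sigma),\qquad \sigma\in\mathrm{Gal}(\overline\Q/\Q).
\end{equation}

The Hecke field generation problem asks whether such values generate the fields in which they lie. For conductors that are powers of a fixed prime, Luo \& Ramakrishnan \cite{LR} showed that the twisted values, together with roots of unity, generate the Hecke field over the cyclotomic tower. Sun \cite{Sun} obtained generation by a single value in that setting; see also Kwon \& Sun \cite{KS}. Blomer, Burungale, Michel and Min \cite{BBMM} treated the squares of the values, again in a fixed tower, and raised the general question of whether an algebraic $L$-value generically generates its field of definition as it varies in a family.

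Here we answer this question for the family of twists by the characters modulo a large prime. For this family Chinta \cite{Chinta} proved, in the elliptic curve case, that $L(f,\chi)\neq0$ when $\chi$ has order at least $p^{7/8+\ve}$; see \cite{BFKMMS} for the analytic theory and \cite{Recent} for recent work on non-vanishing. We know of no earlier result determining the field generated by the value. There are two obstructions to keep in mind.

\begin{example}\label{Ex}
We always have
\begin{equation}\label{conjugate}
\overline{\LL(f,\chi)}=\LL(f,\overline\chi)=\omega_f\,\overline\chi(-N_f)\LL(f,\chi).
\end{equation}
\begin{itemize}
\item[(a)] A nonzero $\LL(f,\chi)$ is real if and only if $\chi(-N_f)=\omega_f$.
\item[(b)] For infinitely many $p$ the quadratic character has $\LL(f,\chi)=0$.
\end{itemize}
\end{example}

When $N_f=1$ the condition in (a) holds for half of the characters. The most that we can ask for is therefore
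\begin{equation}\label{gen}
\Q(\LL(f,\chi))=\begin{cases}K_f(\chi),&\text{if }\chi(-N_f)\neq\omega_f,\\ K_f(\chi)\cap\mathbb R,&\text{if }\chi(-N_f)=\omega_f,\end{cases}
\end{equation}
and by (b) some characters must in general be excluded. We show that there are few of them, whatever the prime.

\begin{theorem}\label{main}
For every prime $p\nmid N_f$, equation \eqref{gen} holds for all but $O(p/(\log p)^{1/55})$ of the characters mod $p$.
\end{theorem}

Among the characters of large order there are no exceptions at all.

\begin{theorem}\label{largeorder}
If $p$ is sufficiently large then \eqref{gen} holds for every character mod $p$ of order at least $p/(\log p)^{1/56}$.
\end{theorem}

For example, if $f$ is attached to an elliptic curve over $\Q$, $p$ is large and $\chi$ has order $p-1$, then $\LL(f,\chi)$ generates the field of $(p-1)$st roots of unity. Both theorems come from the fact that one value usually determines the form and the character.

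\begin{theorem}\label{determine}
Let $f$ and $g$ be newforms as above. For all but $O(p/(\log p)^{1/55})$ characters $\chi$ mod $p$ the following holds. If $\chi'$ is a character mod $p$ of the same order as $\chi$, and $\LL(f,\chi)=\LL(g,\chi')$, then $f=g$ and $\chi'=\chi$ or $\overline\chi$.
\end{theorem}

We can write $\chi'=\chi^k$ with $\gcd(k,p-1)=1$, so we need to compare $L(f,\theta)$ and $L(g,\theta^k)$ as $\theta$ runs through conjugates of $\chi$. Mixed averages with fixed exponents were studied for Dirichlet $L$-functions by Fouvry, Kowalski and Michel \cite{Toroidal}, but we have no control over the size of $k$. Set
\begin{equation}\label{defd}
d:=\max\{\gcd(k-1,p-1),\ \gcd(k+1,p-1)\}.
\end{equation}
We use a division into cases from work on the permutations $Ax^k$ mod $p$ \cite{BCPP,CMPR}: binomial exponential sums when the gcd is small, and restriction to a coset on which the power map is linear when it is large. For small $d$ we show in Section \ref{secheight} that $x\mapsto x^k$ rarely takes a fraction of small height to another one. It follows in Section \ref{secsmall} that the two $L$-values are large at different characters. For large $d$ we pass in Section \ref{seclarge} to conjugates with $\theta^{\pm k}=\theta\psi$ for a fixed $\psi$, and use the oscillation of the Gauss sums.

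Throughout, $p$ is sufficiently large, $\ell$ denotes a prime, $\tau_j$ is the $j$-fold divisor function, $\tau=\tau_2$, and $e_p(x)=\exp(2\pi ix/p)$. The number $\ve>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\ve$, the forms and their periods.

\section{A conjecture}

We have not tried to optimize the exponent in Theorem \ref{largeorder}. The argument of Section \ref{secsmall} saves only a power of $\log p$, so it does not reach characters of order $p^{1-\delta}$. We expect the truth to be much stronger.

\begin{conjecture}
For fixed $\delta>0$ and $p$ sufficiently large, \eqref{gen} holds for every character mod $p$ of order at least $p^\delta$.
\end{conjecture}

\section{Averages over Galois orbits}

Writing $\lambda=\lambda_f$, we shall use Deligne's bound $|\lambda(n)|\le\tau(n)$ and the Rankin--Selberg estimates
\begin{equation}\label{RS}
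\sum_{n\le x}\lambda(n)^2\asymp x,\qquad \sum_{\ell\le x}\frac{\lambda(\ell)^2}{\ell}=\log\log x+O(1).
\end{equation}
For non-principal $\theta$ mod $p$ and any $U>0$, the approximate functional equation \cite[Chapters 5 and 14]{IK} reads
\begin{equation}\label{AFE}
L(f,\theta)=\sum_n\frac{\lambda(n)\theta(n)}{\sqrt n}W\Big(\frac n{pU}\Big)
+\omega_f\theta(N_f)\frac{G(\theta)^2}{p}\sum_n\frac{\lambda(n)\overline\theta(n)}{\sqrt n}W\Big(\frac{nU}p\Big).
\end{equation}
Here $W(t)=\Gamma(\kappa_f/2,2\pi t/\sqrt{N_f})/\Gamma(\kappa_f/2)$ is a normalized incomplete gamma function. It satisfies $W(t)=1+O(t)$, and each $t^jW^{(j)}(t)$ is bounded and decays exponentially.

Let $\E$ denote the average over all $p-1$ characters $\theta$ mod $p$, where $G(\theta)=\sum_{u=1}^{p-1}\theta(u)e_p(u)$ in all cases. For any character $\psi$ and $p\nmid x$, Weil's bound gives
\begin{equation}\label{Weil}
|\E\,\theta(x)G(\theta)G(\theta\psi)|=\Big|\sum_{uvx\equiv1}\psi(v)e_p(u+v)\Big|\le2\sqrt p.
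\end{equation}

For a character $\chi$ let $I:=(p-1)/\ord\chi$, and let $e_\chi(x)$ be the order of the root of unity $\chi(x)$. For each $e\mid\ord\chi$ there are $I\varphi(e)$ residues with $e_\chi(x)=e$, all lying in the subgroup of $\mathbb F_p^*$ of order $eI$. For $m\mid\ord\chi$ put
$$ \OO_m(\chi):=\{\chi^a\ :\ \gcd(a,\ord\chi)=1,\ a\equiv1\text{ mod }m\}, $$
and write $\langle\cdot\rangle$ for the average over $\theta$ in this orbit. If $e=e_\chi(x)$ then $\langle\theta(x)\rangle$ is the average of $\chi(x)^a$ over the units $a$ mod $e$ with $a\equiv1$ mod $\gcd(m,e)$. Factoring over the prime powers in $e$, its absolute value is $0$ or $\varphi(\gcd(m,e))/\varphi(e)$. Hence
\begin{equation}\label{weights}
|\langle\theta(x)\rangle|\le\frac{m}{\varphi(e_\chi(x))},\qquad \sum_{x=1}^{p-1}|\langle\theta(x)\rangle|\le mI\tau(p-1).
\end{equation}
Expanding any function $F$ on the characters as a combination of the $\overline\theta(x)$, we get
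\begin{equation}\label{complete}
|\langle F\rangle|\le mI\tau(p-1)\max_{p\nmid x}|\E\,\theta(x)F(\theta)|.
\end{equation}

By a \emph{fraction} we mean a positive rational $s=a/b$ in lowest terms, and its \emph{height} is $H(s):=ab$. There are at most $Z(1+\log Z)$ fractions of height at most $Z\geq 1$, and those of height less than $\sqrt p$ are distinct mod $p$. The first part of the next theorem is due to Bourgain, Konyagin and Shparlinski \cite{BKS}. We include a short proof, along the lines of Cilleruelo \cite{Cill}.

\begin{theorem}\label{products}
Any set $T$ of fractions of height at most $Z$ has $|TT|\gg|T|^2Z^{-\ve}$. If $Z\le p^{1/5}$, a coset of a subgroup of $\mathbb F_p^*$ of order $n$ contains $O(n^{1/2}Z^\ve)$ fractions of height at most $Z$.
\end{theorem}

\begin{proof}
Let $T_{\gamma,\delta}$ be the set of $a/b$ in $T$ with $\gamma\mid a$, $\delta\mid b$, so that $\sum|T_{\gamma,\delta}|\ll Z^\ve|T|$. Let $n_{\gamma,\delta}$ count the pairs $a/b$, $a'/b'$ in $T$ with $\gcd(a,b')=\gamma$ and $\gcd(a',b)=\delta$. Plainly $n_{\gamma,\delta}\le|T_{\gamma,\delta}||T_{\delta,\gamma}|$. The product of such a pair determines $aa'$ and $bb'$, so also $n_{\gamma,\delta}\ll Z^\ve|TT|$. Hence
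$$ |T|^2=\sum n_{\gamma,\delta}\ll Z^\ve|TT|^{1/2}\sum|T_{\gamma,\delta}|^{1/2}|T_{\delta,\gamma}|^{1/2}\ll Z^\ve|TT|^{1/2}|T|. $$
In the second statement the elements of $TT$ are distinct mod $p$ and lie in one coset, so $|TT|\le n$.
\end{proof}

We call $\chi$ \emph{regular} if $I\le\exp((\log p)^{5/8})$ and
$$ \Theta(\chi):=\sum_{1<H(s)\le p^{1/5}}\frac{H(s)^{-0.49}}{\varphi(e_\chi(s))}\le(\log p)^{-1/50}. $$
Notice that this depends only on the order of $\chi$.

\begin{theorem}\label{regular}
All but $O(p/(\log p)^{1/20})$ characters mod $p$ are regular.
\end{theorem}

\begin{proof}
Since $p-1$ has $O(\log p)$ prime factors,
\begin{equation}\label{divisors}
\sum_{e\mid p-1}e^{-2/5}\le\prod_{\ell\mid p-1}(1-\ell^{-2/5})^{-1}\le\exp\big(O((\log p)^{3/5})\big).
\end{equation}
At most $p/I$ characters have a given index $I\mid p-1$, so by \eqref{divisors} the first condition fails for $O(p/\log p)$ of them.

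If $s$ has order $n$ mod $p$, the average of $1/\varphi(e_\chi(s))$ over all $\chi$ is $\tau(n)/n$. For $s\neq1$ we have $H(s)^n>p$, so the $s$ with $H(s)\le(\log p)^{1/2}$ contribute $O((\log p)^{-1/2})$ to the average of $\Theta$. For $Z\le p^{1/5}$, Theorem \ref{products} gives
$$ \sum_{H(s)\le Z}\frac{\tau(n)}n\ll Z^\ve\sum_{n\le Z^{2/3}}n^{-1/2}+Z^{1+\ve}Z^{-2/3}\ll Z^{1/3+\ve}, $$
so the $s$ with $Z/2<H(s)\le Z$ contribute $O(Z^{-0.15})$. Thus $\Theta$ has average $O((\log p)^{-0.075})$, and the second condition fails for $O(p(\log p)^{-0.055})$ characters.
\end{proof}

Given $f$ and $g$, we fix $m_0$ such that the maximal abelian subfield of $K_fK_g$ lies in the field of $m_0$th roots of unity, and set
$$ \OO(\chi):=\OO_{\gcd(m_0,\ord\chi)}(\chi),\qquad D(\theta):=\sum_{n\le p^{1/800}}\frac{\lambda_f(n)\theta(n)}{\sqrt n}. $$
The following are Galois averages of the kind used by Rohrlich \cite{Rohrlich} and Chinta \cite{Chinta}.

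\begin{theorem}\label{first}
Suppose that $\chi$ is regular.

\noindent
(a) On any orbit $\OO_m(\chi)$, and for any $x$ in $\mathbb F_p^*$,
$$ \langle\theta(x)L(f,\theta)\rangle=\sum_{n\le p^{1/8}}\frac{\lambda_f(n)}{\sqrt n}\langle\theta(nx)\rangle+O(mp^{-1/16+\ve}). $$

\noindent
(b) On $\OO(\chi)$ we have $\langle\overline\theta(j)L(f,\theta)\rangle=\lambda_f(j)/\sqrt j+o(1)$ for each fixed $j$, and
$$ |\langle L(f,\theta)\overline{D(\theta)}\rangle|\gg\log p,\qquad\langle|D(\theta)|^2\rangle\ll\log p. $$
\end{theorem}

\begin{proof}
(a) Take $U=p^{1/8}$ in \eqref{AFE}, and note that $I\tau(p-1)\ll p^\ve$. By \eqref{Weil} and \eqref{complete} the second sum contributes $O(mp^{-1/2+\ve}(p/U)^{1/2})$. In the first sum, the terms with $n>p^{1/8}$ in any one residue class mod $p$ have total size $O(p^{-1/16+\ve})$, and we apply \eqref{weights}. Replacing $W$ by $1$ in the remaining terms costs $O(p^{-1/2})$.

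(b) Separating the part of $h$ composed of primes dividing $a$, we have
$$ \sum_{h\le p}\frac{\lambda(ha)^2}h\le\sum_{h_1\mid a^\infty}\frac{\tau(ah_1)^2}{h_1}\sum_{h_2\le p}\frac{\lambda(h_2)^2}{h_2}\ll a^\ve\log p. $$
So by Cauchy--Schwarz, for any fraction $s$,
\begin{equation}\label{ratio}
\sum_{\substack{n,j\le p\\ n/j=s}}\frac{|\lambda(n)\lambda(j)|}{\sqrt{nj}}\ll H(s)^{-1/2+\ve}\log p.
\end{equation}
From (a), \eqref{weights} and \eqref{ratio}, both $\langle L(f,\theta)\overline{D(\theta)}\rangle$ and $\langle|D(\theta)|^2\rangle$ equal
$$ \sum_{n\le p^{1/800}}\frac{\lambda(n)^2}n+O(\Theta(\chi)\log p)+o(1), $$
and the sum is $\asymp\log p$ by \eqref{RS}. For fixed $j$ take $x=1/j$ in (a). The terms $n\neq j$ contribute $O_j(\Theta(\chi))$.
\end{proof}

\section{Fractions of small height for small $d$}\label{secheight}

From now on
$$ \eta:=10^{-6},\qquad z:=\exp((\log p)^{2/3}). $$
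The congruence $st^k\equiv\xi$ mod $p$ has at most $Z(1+\log Z)$ solutions in fractions of height at most $Z<\sqrt p$, and for $k=\pm1$, $\xi=1$ this is the right order. When $d$ is small we can save a power.

\begin{theorem}\label{height}
Suppose that $\gcd(k,p-1)=1$, $d\le p^{39/40}$ and $z\le Z\le p^{1/400}$. For any $\xi$ in $\mathbb F_p^*$ there are at most $Z^{1-\eta}$ pairs of fractions with
$$ st^k\equiv\xi\text{ mod }p,\qquad H(s),H(t)\le Z. $$
\end{theorem}

The next theorem lets us replace the fractions by integers, one coordinate at a time.

\begin{theorem}\label{reduce}
Suppose that $Z$ is sufficiently large and $\Delta\ge Z^\eta$. Let $T$ be a set of at least $Z/\Delta$ pairs $(s,t)$ of fractions of height at most $Z$ such that, for any four pairs in $T$,
\begin{equation}\label{freiman}
s_1/s_2=s_3/s_4\quad\text{if and only if}\quad t_1/t_2=t_3/t_4.
\end{equation}
Then there are fractions $s_0,t_0$, a choice of sign, and a $Z'$ with $Z^{1/2}\le Z'\le\Delta^9Z$, such that at least $Z'/\Delta^{14}$ of the pairs have $s_0s^{\pm1}$ an integer at most $Z'$ and $H(t_0t)\le Z'$. If every $t$ is an integer then these $t_0t$ are integers.
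\end{theorem}

\begin{proof}
By \eqref{freiman} each coordinate of a pair determines the other. Discard the pairs with $H(t)<Z/\Delta^2$, of which there are at most $Z/(2\Delta)$. For some powers of two $A,B$, at least $Z/\Delta^2$ of the remaining pairs have $s=a/b$ with $A\le a<2A$, $B\le b<2B$. Thus
$$ Z/\Delta^2\le AB\le Z. $$
Replacing every $s$ by $1/s$ if necessary, we assume that $A\ge B$, so $A\ge Z^{1/2}/\Delta$. Regard these $(a,b)$ as the edges of a bipartite graph, and write $t(a,b)$ for the partner of $a/b$.

By Cauchy--Schwarz there are at least $A^2B/\Delta^4$ triples $(a_1,b_1,a)$ with both $(a_1,b_1)$ and $(a,b_1)$ edges. At most $A^2B/(2\Delta^4)$ of them have fewer than $B/(2\Delta^4)$ common neighbours of $a_1$ and $a$. Hence we can fix an edge $(a_1,b_1)$ and a set $\mathscr A$ of at least $A/(2\Delta^4)$ neighbours of $b_1$, each sharing at least $B/(2\Delta^4)$ neighbours with $a_1$.

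Take $a$ in $\mathscr A$ and write $\rho=t(a,b_1)/t(a_1,b_1)=u/v$. For each common neighbour $b$, \eqref{freiman} gives $t(a,b)=\rho\,t(a_1,b)$. So at least $B/(2\Delta^4)$ fractions $t=\alpha/\beta$ have $H(t)\le Z$ and $H(\rho t)\le Z$. For such a fraction put $\gamma=\gcd(\alpha,v)$ and $\delta=\gcd(\beta,u)$. Then $H(\rho t)=uv\alpha\beta/(\gamma\delta)^2$, and
$$ \frac\alpha\gamma\cdot\frac\beta\delta\le\min\Big\{\frac Z{\gamma\delta},\frac{Z\gamma\delta}{uv}\Big\}\le\frac Z{\sqrt{uv}}. $$
Since $uv\le Z^2$, the number of these fractions is at most $\tau(uv)(1+\log Z)Z/\sqrt{uv}\le\Delta Z/\sqrt{uv}$. Comparing the two counts,
$$ H(\rho)^{1/2}\le2\Delta^5Z/B\le2\Delta^7A. $$

Now write $t_1=t(a_1,b_1)=\alpha_1/\beta_1$ and $t=t(a,b_1)=\alpha/\beta$, and put $\gamma_1=\gcd(\alpha,\alpha_1)$, $\delta_1=\gcd(\beta,\beta_1)$. We have $H(\rho)=H(t)H(t_1)/(\gamma_1\delta_1)^2$, and $H(t)/H(t_1)\le\Delta^2$, so
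$$ H\Big(\frac{\delta_1}{\gamma_1}t\Big)=\frac{H(t)}{\gamma_1\delta_1}=\Big(\frac{H(\rho)H(t)}{H(t_1)}\Big)^{1/2}\le2\Delta^8A. $$
There are at most $\tau(\alpha_1\beta_1)\le\Delta/2$ possibilities for $(\gamma_1,\delta_1)$, so one of them serves for at least $A/\Delta^5$ elements of $\mathscr A$. We take $s_0=b_1$, $t_0=\delta_1/\gamma_1$ and $Z'=\Delta^9A$. If every $t$ is an integer then $t_0t=\alpha/\gamma_1$ is an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
Suppose that there are more than $Z^{1-\eta}$ solutions. They satisfy \eqref{freiman}, since $x\mapsto x^k$ is injective on $\mathbb F_p^*$ and the ratios have height at most $Z^2<\sqrt p$. Apply Theorem \ref{reduce} with $\Delta=Z^\eta$. Then apply it again to the resulting pairs $(t_0t,s_0s^{\pm1})$, with $Z'$ and $\Delta^{14}$ in place of $Z$ and $\Delta$. We obtain a $Z''$ with $Z^{1/4}\le Z''\le Z^2$, and at least $Z''Z^{-196\eta}\ge(Z'')^{1-784\eta}$ pairs of positive integers $n,n'\le Z''$ with
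$$ n'\equiv\xi_1n^{K}\text{ mod }p, $$
for a fixed $\xi_1$ in $\mathbb F_p^*$ and a fixed $K\equiv\pm k$ mod $(p-1)$.

Since $Z''\le p^{1/200}$ we can choose an integer $\nu$ so that $x:=(Z'')^\nu$ has $p^{0.985}<x\le p^{0.99}$. Here $\nu\le4(\log p)^{1/3}$, and so
$$ \sum_{n\le x}\tau_\nu(n)^2\le\sum_{n\le x}\tau_{\nu^2}(n)\le x(1+\log x)^{\nu^2}=x^{1+o(1)}. $$
By Cauchy--Schwarz, the products of $\nu$ of our integers $n$ take at least $x^{1-1568\eta-o(1)}$ different values. Hence
\begin{equation}\label{many}
M:=|\{1\le n\le x\ :\ \xi_1^\nu n^K\text{ mod }p\in[1,x]\}|\ge x^{0.998}.
\end{equation}

On the other hand, Cochrane \& Pinner \cite{CP} proved that for $p\nmid uv$ and $1<K<p-1$,
$$ \Big|\sum_{n=1}^{p-1}e_p(un+vn^K)\Big|\le\gcd(K-1,p-1)+2.292\,p^{89/92}. $$
In our case this is $O(p^{39/40})$, and the sum is $-1$ if exactly one of $u,v$ is divisible by $p$. The finite Fourier coefficients of the characteristic function of $[1,x]$ have absolute sum $O(\log p)$. Expanding both conditions in \eqref{many},
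$$ M\ll x^2/p+p^{39/40}\log^2p\ll x^{0.99}\log^2p, $$
a contradiction.
\end{proof}

\section{Comparing $L$-values for small $d$}\label{secsmall}

In this section $\lambda=\lambda_g$. Let $\mathscr P$ be the set of primes in $(z,y]$, where $y:=\exp((\log p)^{26/27})$, and put
$$ P(\theta):=\sum_{\ell\in\mathscr P}\frac{\lambda(\ell)\theta(\ell)}{\sqrt\ell},\qquad V:=\sum_{\ell\in\mathscr P}\frac{\lambda(\ell)^2}\ell,\qquad r:=\lfloor V/8\rfloor. $$
By \eqref{RS} we have $V=\frac8{27}\log\log p+O(1)$, so Stirling's formula gives
\begin{equation}\label{stirling}
(8/V)^r\,r!\le r!/r^r\ll(\log p)^{-1/27}\log\log p.
\end{equation}
Define
$$ \mathscr G:=\{\theta\ :\ |P(\theta)|^2\ge V^2/8\}. $$
We first show that nearly all of the second moment of $L(g,\theta)$ comes from $\mathscr G$. The use of a short sum over primes to control the size of an $L$-value goes back to Selberg; compare Radziwi\l\l\ \& Soundararajan \cite{RadS}. Sums over $\theta$ involving $L$-values omit the principal character.

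\begin{theorem}\label{concentrate}
We have
$$ \sum_\theta|L(g,\theta)|^2\ll p\log p,\qquad\sum_{\theta\notin\mathscr G}|L(g,\theta)|^2\ll p(\log p)^{26/27}(\log\log p)^2. $$
\end{theorem}

\begin{proof}
Taking $U=1$ in \eqref{AFE} gives $|L(g,\theta)|\le2|S(\theta)|$, where $S(\theta)$ is the first sum there. Orthogonality, and Cauchy--Schwarz in each residue class, give
\begin{equation}\label{mean}
\E\Big|\sum_nc_n\theta(n)\Big|^2\ll\sum_n|c_n|^2(1+n/p)^2.
\end{equation}
With \eqref{RS} this proves the first bound.

Let $u$ denote an integer with all its prime factors in $\mathscr P$, and $v$ an integer with none. Put $Y:=y^{(\log\log p)^2}$ and
$$ F(\theta):=\sum_{u\le Y}\frac{\lambda(u)\theta(u)}{\sqrt u},\qquad R(\theta):=\sum_{v\le p/Y^3}\frac{\lambda(v)\theta(v)}{\sqrt v}. $$
By Rankin's trick,
\begin{equation}\label{tail}
\sum_{u>Y}\frac{\tau_4(u)^2}u\le Y^{-1/\log y}\prod_{\ell\in\mathscr P}(1-3/\ell)^{-16}\ll(\log p)^{-10}.
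\end{equation}
An integer $n=uv$ not occurring in $FR$ has $n>p/Y^3$ or $u>Y$. For those that do occur we use $W(n/p)=1+O(n/p)$. Hence \eqref{RS}, \eqref{mean} and \eqref{tail} give
$$ \E|S-FR|^2\ll\log Y=(\log p)^{26/27}(\log\log p)^2, $$
and it remains to bound the mean square of $FR$ outside $\mathscr G$.

Let $\E_0$ denote expectation when the $\theta(\ell)$ are replaced by independent random variables, uniform on the unit circle. Let
$$ F_\infty:=\prod_{\ell\in\mathscr P}\sum_{j\ge0}\frac{\lambda(\ell^j)\theta(\ell)^j}{\ell^{j/2}}, $$
and let $\E_1$ denote expectation with the density $|F_\infty|^2/\E_0|F_\infty|^2$. The $\theta(\ell)$ are still independent for this density, and $\E_1\theta(\ell)=\lambda(\ell)\ell^{-1/2}+O(\ell^{-3/2})$ for $\ell$ in $\mathscr P$. Therefore $\mu:=\E_1\mathrm{Re}\,P=V+o(1)$, while $\E_0\mathrm{Re}\,P=0$. For either measure, Hoeffding's inequality \cite{Hoeffding} shows that $\mathrm{Re}\,P$ differs from its mean by more than $t$ with probability at most $2\exp(-t^2/(2V))$. So
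\begin{equation}\label{moments}
\E_i|\mathrm{Re}\,P-\E_i\mathrm{Re}\,P|^{2j}\le2(2V)^jj!,\qquad i=0,1,\quad j\ge1.
\end{equation}

Put $Q:=\mathrm{Re}\,P-\mu$. Outside $\mathscr G$ we have $|Q|\ge V/2$. Now $Q^rFR$ is a combination of terms $\theta(a/b)$ with $a\le y^rp/Y^2$ and $b\le y^r$. Since $y^r<Y$, two of these fractions are congruent mod $p$ only when they are equal. Thus
$$ \frac1{p-1}\sum_{\theta\notin\mathscr G}|FR|^2\le(2/V)^{2r}\,\E|Q^rFR|^2=(2/V)^{2r}\,\E_0|Q^rF|^2\;\E_0|R|^2. $$
We write $F=F_\infty-(F_\infty-F)$ and treat the two parts in turn. By \eqref{moments},
$$ (2/V)^{2r}\,\E_0|Q^rF_\infty|^2\le2(8/V)^rr!\;\E_0|F_\infty|^2, $$
and by \eqref{RS},
$$ \E_0|F_\infty|^2\;\E_0|R|^2\le\prod_{\ell\le p}\sum_{j\ge0}\frac{\lambda(\ell^j)^2}{\ell^j}\ll\log p. $$
So the first part is acceptable by \eqref{stirling}. For the second, \eqref{moments} with $i=0$, $j=2r$ gives $\E_0|Q|^{4r}\le(3V)^{4r}$, and \eqref{tail} gives $\E_0|F_\infty-F|^4\ll(\log p)^{-10}$. By Cauchy--Schwarz this part contributes $O(36^r(\log p)^{-4})=O(1)$.
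\end{proof}

Next we show that the characters with $\theta^k$ in $\mathscr G$ carry little of the second moment of $D(\theta)$.

\begin{theorem}\label{independent}
Suppose that $\chi$ is regular, $\gcd(k,p-1)=1$ and $d\le p^{39/40}$. Then on $\OO(\chi)$
$$ \big\langle|D(\theta)|^2\,1_{\mathscr G}(\theta^k)\big\rangle\ll(\log p)^{26/27}\log\log p. $$
\end{theorem}

\begin{proof}
We have $1_{\mathscr G}\le(8/V^2)^r|P|^{2r}$. Write $|P(\theta)|^{2r}=\sum_tb(t)\theta(t)$, a sum over fractions. The multinomial theorem gives $b(1)\le r!V^r$. Every other $t$ that occurs has $z\le H(t)\le y^{2r}\le p^{1/400}$, and
$$ |b(t)|\le(2^rr!)^2H(t)^{-1/2}\sum_{h\le y^r}\frac1h\ll H(t)^{-1/2+\ve}. $$
By Theorem \ref{first}(b), \eqref{weights} and \eqref{ratio},
$$ \big\langle|D(\theta)|^2|P(\theta^k)|^{2r}\big\rangle\ll(r!V^r+\Sigma)\log p,\qquad\Sigma:=\sum_{s,t}\frac{(H(s)H(t))^{-1/2+\ve}}{\varphi(e_\chi(st^k))}, $$
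the sum being over $H(s)\le p^{1/400}$ and $z\le H(t)\le p^{1/400}$. In view of \eqref{stirling} it is enough to show that $\Sigma\ll1$.

Split $\Sigma$ into $O(\log^2p)$ ranges $Z_1/2<H(s)\le Z_1$, $Z_2/2<H(t)\le Z_2$, with $Z:=\max\{Z_1,Z_2\}$ between $z$ and $p^{1/400}$. Let $n(e)$ count the pairs in such a range with $e_\chi(st^k)=e$. Notice that $I$ and the sum in \eqref{divisors} are both $O(Z^\ve)$.

For a given value of $st^k$ mod $p$, each of $s,t$ determines the other. So by Theorem \ref{height},
$$ n(e)\ll I\varphi(e)\min\{Z^{1-\eta},\ Z^\ve\min\{Z_1,Z_2\}\}\ll\varphi(e)(Z_1Z_2)^{1/2}Z^{-\eta/2+\ve}. $$
Also, once one of $s,t$ is fixed, the other lies in a coset of the subgroup of order $eI$. So by Theorem \ref{products},
$$ n(e)\ll\min\{Z_1,Z_2\}(eI)^{1/2}Z^\ve\ll\varphi(e)(Z_1Z_2)^{1/2}e^{-9/20}Z^\ve. $$
We use the first bound for $e\le Z^{\eta/4}$, and the second, with \eqref{divisors}, for larger $e$. This gives
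$$ (Z_1Z_2)^{-1/2+\ve}\sum_{e\mid p-1}\frac{n(e)}{\varphi(e)}\ll Z^{-\eta/4+\ve}+Z^{-\eta/80+\ve}. $$
Hence $\Sigma\ll z^{-\eta/100}\log^2p\ll1$.
\end{proof}

\begin{theorem}\label{smalld}
Let $C$ be fixed, and let $\mathscr B$ be a union of orbits $\OO(\chi)$ of regular characters. Suppose that each of these orbits has a $k$ with $\gcd(k,p-1)=1$, $d\le p^{39/40}$ and
$$ |L(f,\theta)|\le C|L(g,\theta^k)|\quad\text{for all }\theta\in\OO(\chi). $$
Then $|\mathscr B|\ll_C p/(\log p)^{1/55}$.
\end{theorem}

\begin{proof}
For $\theta$ in $\mathscr B$ write $\theta^*=\theta^k$, using the $k$ of its orbit. This map preserves orders and is injective on each orbit. There are at most $m_0$ orbits of each order, so it is at most $m_0$-to-one. Summing Theorem \ref{first}(b) over the orbits,
$$ |\mathscr B|\log p\ll\sum_{\theta\in\mathscr B}|L(f,\theta)D(\theta)|\ll\sum_{\theta\in\mathscr B}|L(g,\theta^*)D(\theta)|. $$
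Separate the terms according to whether $\theta^*$ is in $\mathscr G$. By Cauchy--Schwarz the last sum is
$$ \ll\Big(\sum_{\theta\notin\mathscr G}|L(g,\theta)|^2\sum_{\theta\in\mathscr B}|D(\theta)|^2\Big)^{1/2}+\Big(\sum_\theta|L(g,\theta)|^2\sum_{\substack{\theta\in\mathscr B\\ \theta^*\in\mathscr G}}|D(\theta)|^2\Big)^{1/2}. $$
Theorems \ref{first}(b), \ref{concentrate} and \ref{independent} bound this by $O(p(\log p)^{53/54}\log\log p)$.
\end{proof}

\section{Comparing $L$-values for large $d$}\label{seclarge}

When $d$ is large, $\theta$ and $\theta^{\pm k}$ might agree at every prime in $\mathscr P$, and we need a different argument. We use the following case of Fouvry, Kowalski and Michel \cite[Theorem 1.2]{FKM}. If $\psi$ is a non-principal character mod $p$, $a$ is any integer, and $\Phi$ is a smooth function supported in $[1,2]$ with $\Phi^{(j)}\ll_j1$, then
\begin{equation}\label{FKM}
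\sum_n\lambda_g(n)\psi(n+a)\Phi(n/M)\ll M^{1/2}p^{3/8+\ve}(1+M/p)^{1/2}.
\end{equation}
Their theorem applies because $\psi(n+a)$ is the trace function of a translated Kummer sheaf, which is an irreducible Fourier sheaf of bounded conductor.

\begin{theorem}\label{larged}
Suppose that $\chi$ is regular, $\gcd(k,p-1)=1$ and $d>p^{39/40}$. If $\LL(f,\theta)=\LL(g,\theta^k)$ for all $\theta$ in $\OO(\chi)$, then $f=g$ and $\chi^k=\chi$ or $\overline\chi$.
\end{theorem}

\begin{proof}
Choose the sign so that $d=\gcd(\pm k-1,p-1)$, and put
$$ \psi:=\chi^{\pm k-1},\qquad m:=\gcd(m_0\ord\psi,\ \ord\chi). $$
Then $\ord\psi\le(p-1)/d$, so $m\ll p^{1/40}$. We average over $\OO_m(\chi)\subseteq\OO(\chi)$. Since $\ord\psi\mid m$, every $\theta$ in this orbit has $\theta^{\pm k}=\theta\psi$. These $\theta$ all have the same parity. Using $G(\theta)G(\overline\theta)=\theta(-1)p$, and \eqref{conjugate} in the case of the minus sign, our hypothesis becomes
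\begin{equation}\label{relation}
L(f,\theta)=\rho\,\overline\theta(J)\frac{G(\theta)G(\overline{\theta\psi})}pL(g,\theta\psi),
\end{equation}
where $J=1$ or $N_g$, and $\rho$ is independent of $\theta$ with $|\rho|\asymp1$.

\vspace{1ex}\noindent
{\bf Case 1:} $\psi$ is not principal.

By \eqref{AFE} with $U=p^{1/8}$, the right side of \eqref{relation} is $\rho\,\overline\theta(J)(F_1(\theta)+F_2(\theta))$, where
\begin{align*}
F_1(\theta)&:=\frac{G(\theta)G(\overline{\theta\psi})}p\sum_n\frac{\lambda_g(n)\theta\psi(n)}{\sqrt n}W\Big(\frac n{pU}\Big),\\
F_2(\theta)&:=\omega_g\,\theta\psi(-N_g)\frac{G(\theta)G(\theta\psi)}p\sum_n\frac{\lambda_g(n)\overline{\theta\psi}(n)}{\sqrt n}W\Big(\frac{nU}p\Big).
\end{align*}
We use these formulas to define $F_1,F_2$ for all characters $\theta$. For $p\nmid x$, \eqref{Weil} gives $\E\,\theta(x)F_2(\theta)\ll p^{-1/16+\ve}$. By orthogonality,
$$ \E\,\theta(x)G(\theta)G(\overline{\theta\psi})=\sum_{u=1}^{p-1}\overline\psi(xu)e_p(u+xu)=\overline\psi(x)\psi(1+x)G(\overline\psi), $$
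and so
$$ \E\,\theta(x)F_1(\theta)=\frac{G(\overline\psi)}p\sum_{p\nmid n}\frac{\lambda_g(n)}{\sqrt n}\psi(n+x^{-1})W\Big(\frac n{pU}\Big). $$
Restoring the multiples of $p$ changes the sum by $O(1)$. A smooth dyadic partition and \eqref{FKM} then bound the right side by $O(p^{-1/8+\ve}U^{1/2})=O(p^{-1/16+\ve})$. Hence \eqref{complete} gives
\begin{equation}\label{tiny}
\langle\theta(x)L(f,\theta)\rangle\ll p^{1/40-1/16+\ve}\quad\text{for all }x\in\mathbb F_p^*.
\end{equation}

Following Chinta \cite{Chinta}, we now insert a mollifier. Let $\mu_f$ be the Dirichlet inverse of $\lambda_f$, so that $|\mu_f(j)|\le\tau(j)$, and put
$$ M(\theta):=\sum_{j\le p^{1/16}}\frac{\mu_f(j)\theta(j)}{\sqrt j}. $$
By \eqref{tiny} we have $\langle M(\theta)L(f,\theta)\rangle\ll p^{1/40-1/32+\ve}=o(1)$. But by Theorem \ref{first}(a),
$$ \langle M(\theta)L(f,\theta)\rangle=1+\sum_{p^{1/16}<n\le p^{3/16}}\frac{c_n}{\sqrt n}\langle\theta(n)\rangle+O(p^{1/40-1/32+\ve}) $$
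with $|c_n|\le\tau_4(n)$, and by \eqref{weights} the sum is also $O(p^{1/40-1/32+\ve})$. So this case cannot occur.

\vspace{1ex}\noindent
{\bf Case 2:} $\psi$ is principal.

Here $\chi^k=\chi$ or $\overline\chi$, the orbit is $\OO(\chi)$, and \eqref{relation} reads $L(f,\theta)=\rho'\,\overline\theta(J)L(g,\theta)$ with $\rho'=\rho\chi(-1)$. Theorem \ref{first}(b), applied to both forms, gives for each fixed $j$
$$ \lambda_f(j)=\rho'J^{-1/2}\lambda_g(jJ)+o(1). $$
Taking $j=1$ shows that $\rho'J^{-1/2}\lambda_g(J)=1+o(1)$. Hence $\lambda_f(\ell)=\lambda_g(\ell)+o(1)$ for each fixed prime $\ell\nmid N_g$. If $f\neq g$, strong multiplicity one supplies such a prime with $\lambda_f(\ell)\neq\lambda_g(\ell)$, a contradiction for large $p$.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{largeorder} and \ref{determine}}

\begin{proof}[Proof of Theorem \ref{determine}]
By Theorem \ref{regular} we need only count the regular $\chi$ for which the conclusion fails. For such a $\chi$ there is a $k$ with $\gcd(k,p-1)=1$ and
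\begin{equation}\label{bad}
\LL(f,\chi)=\LL(g,\chi^k),\qquad(g,\chi^k)\neq(f,\chi),(f,\overline\chi).
\end{equation}
Each $\theta$ in $\OO(\chi)$ is the image of $\chi$ under an automorphism of a cyclotomic field that fixes the $m_0$th roots of unity. By the choice of $m_0$, this extends to an automorphism of $\overline\Q$ fixing $K_fK_g$. So by \eqref{recip}, \eqref{bad} holds with the same $k$ for every character in $\OO(\chi)$.

Theorem \ref{larged} now shows that $d\le p^{39/40}$. Moreover $|L(f,\theta)|\le C|L(g,\theta^k)|$ on $\OO(\chi)$, with $C=\max_\pm|\Omega_f^\pm/\Omega_g^\pm|$. The result follows from Theorem \ref{smalld}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Remove the exceptional characters of Theorem \ref{determine} for each of the finitely many conjugates $g$ of $f$, and the characters of order at most $6$. Suppose that $\chi$ remains and that $\sigma\in\mathrm{Gal}(\overline\Q/\Q)$ fixes $\LL(f,\chi)$. By \eqref{recip} we have $\LL(f,\chi)=\LL(f^\sigma,\chi^\sigma)$, so $f^\sigma=f$ and $\chi^\sigma=\chi$ or $\overline\chi$. Since $K_f$ is totally real, $\sigma$ acts on $K_f(\chi)$ as the identity or as complex conjugation. Hence
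$$ K_f(\chi)\cap\mathbb R\subseteq\Q(\LL(f,\chi))\subseteq K_f(\chi). $$
The first field is not $\Q$, so $\LL(f,\chi)\neq0$. It has index two in the last, and \eqref{gen} follows from Example \ref{Ex}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{largeorder}]
If \eqref{gen} fails for $\chi$, then by \eqref{recip} it fails for $\chi^\sigma$ whenever $\sigma$ fixes $K_f$. When $\ord\chi\ge p/(\log p)^{1/56}$ this gives at least
$$ \frac{\varphi(\ord\chi)}{[K_f:\Q]}\gg\frac p{(\log p)^{1/56}\log\log p} $$
exceptions, contradicting Theorem \ref{main} for large $p$.
\end{proof}

\section{Proof of the example}

\begin{proof}[Proof of Example \ref{Ex}]
The first equality in \eqref{conjugate} is \eqref{recip} for complex conjugation. The functional equation
$$ L(f,\chi)=\omega_f\chi(N_f)\frac{G(\chi)^2}pL(f,\overline\chi) $$
and the identity $G(\chi)G(\overline\chi)=\chi(-1)p$ give $G(\overline\chi)L(f,\chi)=\omega_f\chi(-N_f)G(\chi)L(f,\overline\chi)$, which is the second. Part (a) is immediate.

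For (b), since $-N_f$ is not a square there are infinitely many $p$ for which the quadratic character has $\chi(-N_f)=-\omega_f$. For these \eqref{conjugate} reads $\LL(f,\chi)=-\LL(f,\chi)$.
\end{proof}

\end{document}
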